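\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,enumitem,parskip}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}
\setlist[enumerate,1]{label={(\alph*)}}
\newcommand{\bA}{\mathbb A}\newcommand{\bC}{\mathbb C}\newcommand{\bF}{\mathbb F}
\newcommand{\bG}{\mathbb G}\newcommand{\bP}{\mathbb P}\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}\newcommand{\bZ}{\mathbb Z}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cV}{\mathcal V}\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fj}{\mathfrak j}\newcommand{\fl}{\mathfrak l}\newcommand{\fp}{\mathfrak p}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
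\DeclareMathOperator{\Out}{Out}\DeclareMathOperator{\rk}{rank}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\cp}{cp}\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\init}{in}\DeclareMathOperator{\Frob}{Frob}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Nielsen orbits on higher rank Markoff varieties]{Jacobi sums and Nielsen orbits on higher rank Markoff varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove strong approximation for a family of character varieties of the once-punctured torus in every rank. For $n\ge2$ and $t\ne0,1$, consider the pairs $(A,B)$ in $\SL_n$ with $\rk(AB-tBA)=1$, up to conjugation. They form a multiplicative Calogero--Moser space of dimension $2n-2$, which for $n=2$ is a generalized Markoff surface. We show that for all large primes $p$, the group $\SL_2(\bZ)$ acts transitively on the $\bF_p$-points outside a proper closed subscheme that does not depend on $p$. Over $\bC$, this subscheme is exactly the set of points whose orbit is not Zariski dense. The same holds for $\SU_n(\bF_p)$. For $t=-1$, every non-exceptional solution in $\SL_n(\bF_p)$ therefore lifts, up to conjugation, to $\SL_n(\bZ)$.

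The proof adjoins to $\SL_2(\bZ)$ the action of a Galois group on the cusps of the Hurwitz space. We compute this action by Jacobi sums, and use the theorems of Stickelberger and Weil to show that it moves a point through a subgroup of bounded index of a maximal torus, even when the Dehn twist has small order.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Nielsen equivalence}\label{intro:nielsen}

Let $F_2$ be the free group on two generators, and let $\Gamma$ be the group of its automorphisms that have determinant one on the abelianization. For any group $G$, the group $\Gamma$ acts on $G\times G=\Hom(F_2,G)$. It contains the moves
\[
 \tau(A,B)=(A,AB),\qquad \rho(A,B)=(B,A^{-1}),
\]
and it preserves the conjugacy class of $[A,B]=ABA^{-1}B^{-1}$. Modulo inner automorphisms, $\Gamma$ is the mapping class group $\SL_2(\bZ)$ of the once-punctured torus, and $\tau$ is a Dehn twist. For finite $G$, the orbits of generating pairs index the components of the Hurwitz space of $G$-covers of elliptic curves branched over the origin \cite[\S2]{Ch24}. The basic problem is to decide to what extent the commutator determines the orbit.

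For $G=\SL_2(\bF_p)$ this is a question about the cubic surfaces
\begin{equation}\label{eq:markoff}
 x^2+y^2+z^2-xyz=\tr[A,B]+2,\qquad (x,y,z)=(\tr A,\tr B,\tr AB).
\end{equation}
McCullough and Wanderley \cite{MW} conjectured the answer. Bourgain, Gamburd and Sarnak \cite{BGS16} recast it as a strong approximation principle: modulo a large prime there should be one big orbit, and all other orbits should come from characteristic zero.

This is now a theorem. For the Markoff surface it follows from the giant orbit constructed in \cite{BGS26} and from Chen's divisibility theorem \cite{Ch24}. For the other surfaces, Martin \cite{Ma} treated the primes outside certain congruence classes. The remaining large primes were settled by combining Kingsbury-Neuschotz's giant orbit \cite{KN} with Chen's lower bound for orbit sizes \cite{Ch26}. Jiang \cite{Ji} has since made the threshold explicit, and Jabara \cite{Ja} has announced the Markoff case for all $p\ge5$.

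Much less is known in higher rank. Garion and Shalev \cite{GS} showed that the number of orbits for a finite simple group tends to infinity with its order. Chen, Lubotzky and Tiep \cite{CLT} found generating pairs of $\SL_3(\bF_q)$ and $\SU_3(\bF_q)$ that are fixed by $\Gamma$ up to conjugation. To our knowledge, the strong approximation principle has not been proved for any noncentral commutator class in any $\SL_n$ with $n\ge3$.

\subsection{Calogero--Moser spaces}\label{intro:cm}

We prove the principle for every $n$, for the noncentral commutator classes of smallest dimension. These consist of the matrices with an eigenspace of codimension one. For $t\ne0,1$ put
\[
 \cX_t:=\{(A,B)\in\SL_n\times\SL_n:\ \rk(AB-tBA)=1\}.
\]
Since $AB-tBA=([A,B]-t)BA$, this variety is stable under $\Gamma$. Its quotient by conjugation is the $\SL_n$ form of the multiplicative Calogero--Moser space, the phase space of the Ruijsenaars--Schneider system \cite{Ob}. For $n=2$ we recover \eqref{eq:markoff} with $\tr[A,B]=t+t^{-1}$. The $\cX_t$ are the fibers of a scheme $\cX$ over $\bZ[t,1/t(t-1)]$.

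Let $p$ be a prime and let $\epsilon=\pm1$. Put $G=\SL_n(\bF_p)$ if $\epsilon=1$, and $G=\SU_n(\bF_p)\subset\SL_n(\bF_{p^2})$ if $\epsilon=-1$. We call $t\in\overline\bF_p$ \emph{admissible} if $t\ne1$ and $t^{p-\epsilon}=1$, and we write $\cX_t(G)$ for the set of points of $\cX_t$ in $G\times G$. An \emph{orbit} of pairs means an equivalence class under $\Gamma$ together with simultaneous conjugation in $\GL_n$.

\begin{theorem}[Transitivity]\label{thm:main}
For every $n\ge2$ there are an integer $p_0$ and a closed subscheme $\cZ\subset\cX$, stable under $\Gamma$ and under conjugation, with the following properties.
\begin{enumerate}
\item Over every algebraically closed field and for every $t\ne0,1$, the variety $\cX_t$ is irreducible and $\cZ_t$ is a proper closed subset. Over $\bC$, a point lies in $\cZ_t$ if and only if its orbit is not Zariski dense in $\cX_t$.
\item For every prime $p>p_0$, both signs $\epsilon$ and every admissible $t$, the set $\cX_t(G)\setminus\cZ_t$ is a single orbit.
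\end{enumerate}
\end{theorem}

Membership in the big orbit can be certified from the eigenvalues of one matrix.

\begin{definition}\label{def:generic}
Fix $t\ne0,1$, and let $A\in\SL_n$ have eigenvalues $a_1,\dots,a_n$. We call $A$ \emph{nonresonant} if $a_i\ne a_j$ and $a_i\ne ta_j$ for all $i\ne j$. For $M\ge1$ we call $A$ \emph{$M$-generic} if
\[
 t^{c_0}a_1^{c_1}\cdots a_n^{c_n}\ne1
\]
for all integers $c_0,\dots,c_n\in[-M,M]$ with $c_1+\dots+c_n=0$ and $(c_1,\dots,c_n)\ne0$. An $M$-generic matrix is nonresonant. We apply both terms to a pair $(A,B)$ when they apply to $A$.
\end{definition}

\begin{theorem}[Generic pairs]\label{thm:generic}
For every $n\ge2$ there are $M$ and $p_0$ such that, for $p>p_0$, both signs $\epsilon$ and every admissible $t$, the $M$-generic pairs in $\cX_t(G)$ all lie in one orbit.
\end{theorem}

Since $M$ does not depend on $p$, the theorem applies to matrices $A$ whose order stays bounded as $p$ grows.

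\begin{corollary}[See \S\ref{sec:corollaries}]\label{cor:nielsen}
For $p$ large in terms of $n$, the orbit of Theorem~\ref{thm:main}(b) consists of generating pairs of $G$, and its complement in $\cX_t(G)$ has proportion $O_n(1/p)$.
\end{corollary}

The subscheme $\cZ$ cannot be replaced by the locus of non-generating pairs. The pairs of \cite{CLT} come from the Burau representation with a parameter $s$, and multiplying their matrices shows that $\rk(AB-s^2BA)=1$ when $s^6\ne1$. These fixed points of $\Gamma$ therefore lie in $\cZ$.

\subsection{Strong approximation and the case $t=-1$}

For $n=2$ and $t=-1$, equation \eqref{eq:markoff} is the Markoff equation. The lifting of its solutions from $\bF_p$ to $\bZ$ extends to all ranks.

\begin{corollary}[See \S\ref{sec:corollaries}]\label{cor:lifting}
For $p$ large in terms of $n$, every pair $(A,B)$ in $\SL_n(\bF_p)$ that satisfies $\rk(AB+BA)=1$ and lies outside $\cZ_{-1}$ is conjugate under $\GL_n(\bF_p)$ to the reduction of a pair in $\SL_n(\bZ)$ satisfying the same equation.
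\end{corollary}

For $n=2$ and any $t$, the traces of $A$ and $B$ take boundedly many values on $\cZ_t$, so $\cZ_t$ contains boundedly many conjugacy classes. In that case Theorem~\ref{thm:main} gives a new proof of the transitivity recalled in \S\ref{intro:nielsen}, apart from the explicit list of exceptions. We use none of the rank one results.

\subsection{Strategy of the proof of Theorem~\ref{thm:generic}}

Fix a nonresonant $A\in G$. The conjugacy classes of pairs $(A,B)$ in $\cX_t(G)$ form a \emph{fiber} $Y_A$, which is a torsor under the centralizer of $A$ in $G$. This centralizer is a torus with about $p^{n-1}$ points, but the Dehn twist supplies only the cyclic subgroup generated by $A$. For $n=2$, Bourgain, Gamburd and Sarnak enlarge the order of $A$ step by step, using bounds for the number of points of a curve in a product of multiplicative subgroups. We know of no adequate bound of this kind for a cyclic subgroup of a torus of higher dimension. We enlarge the acting group instead.

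\begin{enumerate}[label={(\arabic*)}]
\item \emph{The Galois group acts on each fiber by translations} (\S\ref{sec:gluing}). The Tate curve gives a Galois action on conjugacy classes of pairs, and this action permutes the $\Gamma$-orbits. At the cusp, a pair becomes a local system on $\bP^1\setminus\{0,1,\infty\}$ together with a gluing of its fibers at $0$ and $\infty$. In our case the local system is hypergeometric, hence rigid. So the absolute Galois group of a cyclotomic field changes only the gluing.

\item \emph{The translations include all squares} (\S\S\ref{sec:frobenius}--\ref{sec:image}). Frobenius elements act by quotients of Jacobi sums. These form Hecke characters, and their infinity types attach a cocharacter of the torus to each place above $p$. For generic $A$, these cocharacters generate a lattice containing twice the full cocharacter lattice.

\item \emph{The enlarged group is transitive on generic pairs} (\S\ref{sec:fibers} and \S\ref{sec:proof}). Two fibers are joined through a third, on which the second matrix has a fixed characteristic polynomial. The Lang--Weil estimate supplies this fiber once a certain fiber product is known to be irreducible.

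\item \emph{Return to $\Gamma$} (\S\ref{sec:proof}). If $A$ generates its centralizer, then $Y_A$ lies in a single $\Gamma$-orbit. By (1), this orbit is stable under the Galois group. By (3), it contains every generic pair.
\end{enumerate}

The description of cusps by three-point covers is developed in \cite[\S4]{Ch24}. Chen \cite{Ch26} selects a place above $p$ according to the local exponents of such a cover, in order to prove bad reduction for $n=2$. The selection in step (2) is of the same kind, although no stable reduction theory enters here. That Jacobi sums govern part of the Galois action on the fundamental group of $\bP^1\setminus\{0,1,\infty\}$ goes back to Ihara \cite{Ih}. Step (3) is a higher dimensional version of the way conics of maximal order are joined in \cite[\S3]{BGS26}.

\begin{remark}
Step (1) depends on rigidity, and we make no claim about other commutator classes. We also do not treat non-prime fields or classify the orbits inside $\cZ$.
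\end{remark}

\subsection{Organization and conventions}

Section~\ref{sec:pairs} contains the linear algebra of $\cX_t$. The Galois action is computed in \S\ref{sec:galois}, and the irreducibility statement is proved in \S\ref{sec:fibers}. These two sections are independent, and \S\ref{sec:collation} combines them.

We fix $n\ge2$ and put $r=n-1$. The diagonal torus of $\SL_n$ is $D$, and the centralizer of $A$ in $\SL_n$ is $T_A$. All implied constants depend only on $n$. A variety has \emph{bounded complexity} if the number and degrees of the equations and inequations defining it, and the dimension of the ambient affine space, are bounded in terms of $n$.

\section{Pairs with $\rk(AB-tBA)=1$}\label{sec:pairs}

In the first two subsections, $k$ is an algebraically closed field and $t\in k\setminus\{0,1\}$.

\subsection{Cauchy matrices}

Parts (a) and (b) below give the standard coordinates on the Calogero--Moser space \cite[\S2]{Ob}. Part (c) is a case of Levelt's rigidity theorem \cite[Theorem~3.5]{BH}. We include the proof because we need it in positive characteristic.

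\begin{lemma}\label{lem:cauchy}
Let $A=\diag(a_1,\dots,a_n)\in D$ be nonresonant, and let $C$ be the matrix with entries $1/(a_i-ta_j)$.
\begin{enumerate}
\item The invertible $B$ with $\rk(AB-tBA)\le1$ are the matrices $uCv$ with $u,v$ invertible and diagonal. For these the rank is one, and every minor of $B$ is nonzero.
\item The torus $T_A=D$ acts simply transitively, by $B\mapsto zB$, on the conjugacy classes of pairs $(A,B)\in\cX_t$ with first entry $A$.
\item If $A'$ has eigenvalues $ta_1,\dots,ta_n$ and $\rk(A-A')\le1$, then $(A,A')$ is conjugate to $(A,tCAC^{-1})$. This pair has no invariant subspace other than $0$ and $k^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The rank condition says that $(a_i-ta_j)B_{ij}=u_iv_j$ for some scalars $u_i,v_j$. These are nonzero if $B$ is invertible. All minors of $C$ are nonzero by Cauchy's determinant formula.

(b) Conjugation by a diagonal matrix turns $uCv$ into $vuC$, and it leaves the diagonal entries unchanged. So each class contains exactly one pair $(A,uC)$ with $\det(uC)=1$.

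(c) Write $A'=tBAB^{-1}$. Then $AB-tBA=(A-A')B$, so $B=uCv$ and $A'=u(tCAC^{-1})u^{-1}$. An invariant subspace of $(A,tCAC^{-1})$ is spanned by coordinate vectors, and also by columns of $C$. No column of $C$ lies in a proper coordinate subspace.
\end{proof}

\subsection{Irreducibility}

For $\GL_n(\bC)$ and $t$ not a root of unity, the following is due to Oblomkov \cite{Ob}. To cover all cases we adapt the count used by Gan and Ginzburg \cite{GG} for almost commuting matrices.

\begin{proposition}\label{prop:irreducible}
The variety $\cX_t$ is irreducible of dimension $n^2-1+2r$.
\end{proposition}

\begin{proof}
Fix any $A\in\SL_n(k)$, and let $Z$ be its centralizer in $\GL_n$. We claim that the set of $B$ with $(A,B)\in\cX_t$ has dimension at most $\dim Z+n-2$.

Let $V$ and $V^t$ denote $k^n$, viewed as a module over a polynomial ring through $A$ and $tA$ respectively. For $0\ne u\in V$ put $Q=V/k[A]u$. Let $E_u$ be the kernel of
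\[
 \End(k^n)\oplus (k^n)^*\longrightarrow\End(k^n),\qquad (B,v)\longmapsto AB-tBA-uv.
\]
Under the trace pairing, the annihilator of the image is $\{X: XA=tAX,\ Xu=0\}=\Hom(Q,V^t)$. Hence
\[
 \dim E_u=n+\dim\Hom(Q,V^t),\qquad \dim Zu=\dim Z-\dim\Hom(Q,V).
\]

Let $q_{\lambda,j}$ be the number of Jordan blocks of $Q$ with eigenvalue $\lambda$ and size at least $j$. Since $k[A]u$ is cyclic, the corresponding number for $V$ is $q_{\lambda,j}+e_{\lambda,j}$ with $e_{\lambda,j}\in\{0,1\}$. Put $\delta_{\lambda,j}=q_{t\lambda,j}-q_{\lambda,j}$. These integers have sum zero, and so
\[
 \dim\Hom(Q,V^t)-\dim\Hom(Q,V)=\sum_{\lambda,j}(q_{\lambda,j}+e_{\lambda,j})\delta_{\lambda,j}
 \le-\tfrac12\sum_{\lambda,j}\delta_{\lambda,j}^2+\tfrac12\sum_{\lambda,j}|\delta_{\lambda,j}|\le0 .
\]
The group $Z$ has finitely many orbits on $V$, as one sees block by block. So the triples $(u,B,v)$ with $u\ne0$ and $(B,v)\in E_u$ form a set of dimension at most $\dim Z+n$. We lose one dimension by rescaling $(u,v)$ to $(\lambda u,\lambda^{-1}v)$, and another by imposing $\det B=1$. This proves the claim.

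It follows that the pairs in $\cX_t$ for which $A$ has a given characteristic polynomial form a set of dimension at most $n^2-1+r$. Thus $\dim\cX_t\le n^2-1+2r$, and the resonant locus has strictly smaller dimension than this bound. On the other hand, $\cX_t$ is the preimage under the commutator map of a subvariety of $\SL_n$ of pure dimension $2r$. Each of its components therefore has dimension at least $n^2-1+2r$. So the nonresonant locus is dense, and it is irreducible by Lemma~\ref{lem:cauchy}(b).
\end{proof}

\subsection{Rational points}\label{sec:rational}

Let $\Omega=\overline\bF_p$. Let $\Phi$ be the endomorphism of $\SL_n(\Omega)$ that raises the entries to the $p$th power, followed by the inverse transpose if $\epsilon=-1$. It is the Frobenius map of an $\bF_p$-structure, and $G$ is its group of fixed points. It raises eigenvalues to the power $\epsilon p$, so it preserves $\cX_t$ when $t$ is admissible.

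We use the estimates of Lang and Weil \cite{LW} in the following form. A subvariety of a bounded power of $\SL_n$, of dimension $e$ and bounded complexity, has $O(p^e)$ points fixed by $\Phi$. If it is irreducible and $\Phi$-stable, it has $p^e+O(p^{e-1/2})$ such points.

Fix an admissible $t$, and let $Y$ be the set of $\GL_n(\Omega)$-conjugacy classes in $\cX_t(G)$. For nonresonant $A\in G$, let $Y_A\subset Y$ be the set of classes whose first entry has the characteristic polynomial of $A$.

\begin{lemma}\label{lem:torsor}
There is $B\in G$ with $(A,B)\in\cX_t$, and $z\mapsto(A,zB)$ is a bijection from $T_A^\Phi$ to $Y_A$. The twist $\tau$ acts on $Y_A$ as translation by $A$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cauchy}, the $B\in\SL_n(\Omega)$ with $(A,B)\in\cX_t$ form one orbit of the connected group $T_A\times T_A$, acting on the left and right. This orbit is $\Phi$-stable, so it has a fixed point $B$ by Lang's theorem. Every class in $Y_A$ contains $(A,zB)$ for a unique $z\in T_A$. The class is $\Phi$-stable, so $\Phi(z)=z$. The last assertion is the definition of $\tau$.
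\end{proof}

Finally, let $S\subset\SL_n$ be a $\Phi$-stable maximal torus obtained by twisting $D$ by an $n$-cycle. Then
\[
 S^\Phi\cong\{z\in D:\ z_{i+1}=z_i^{\epsilon p}\text{ for }i\in\bZ/n\}
\]
is cyclic of order $(p^n-\epsilon^n)/(p-\epsilon)$. In particular it has $\gg p^r/\log\log p$ generators.

\section{The Galois action at a cusp}\label{sec:galois}

Throughout this section $p$ is odd and $t$ is admissible. Put
\[
 d=2\cdot n!,\qquad N=p^d-1,\qquad K=\bQ(\mu_N)\subset\Qbar\subset\bC,\qquad G_K=\Gal(\Qbar/K).
\]

\begin{theorem}\label{thm:galois}
There is $M$, depending only on $n$, such that the following holds. The group $G_K$ acts on $Y$ and permutes the $\Gamma$-orbits. For each nonresonant $A\in G$ it preserves $Y_A$, and it acts there by translations through a homomorphism
\[
 J_A\colon G_K\longrightarrow T_A^\Phi .
\]
If $A$ is $M$-generic, the image of $J_A$ contains the square of every element of $T_A^\Phi$.
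\end{theorem}

Fix a nonresonant $A\in G$, with eigenvalues $a_1,\dots,a_n$. We write elements of $T_A$ as $(z_1,\dots,z_n)$, where $z_i$ is the eigenvalue on the $a_i$-eigenline. There is a permutation $\pi$ with
\begin{equation}\label{eq:phi}
 a_{\pi(i)}=a_i^{\epsilon p},\qquad \Phi(z)_{\pi(i)}=z_i^{\epsilon p}\quad(z\in T_A).
\end{equation}
Hence $t$ and the $a_i$ lie in $\bF_{p^{n!}}$, and their orders divide $N/2$.

Fix a place $\fp$ of $\Qbar$ above $p$, and identify its residue field with $\Omega$. For $x\in\frac1N\bZ/\bZ$, let $[x]\in\Omega$ be the reduction of $\exp(2\pi\sqrt{-1}\,x)$. Write
\[
 a_i=[x_i],\qquad t=[\theta],\qquad x_i,\theta\in\tfrac2N\bZ/\bZ .
\]

\subsection{Gluing on the Tate curve}\label{sec:gluing}

A \emph{local system} is a lisse sheaf of $\Omega$-vector spaces with finite monodromy. Let $U=\bP^1\setminus\{0,1,\infty\}$, with coordinate $w$. For a local system $\cV$ on $U_{\Qbar}$, let $\cV_0$ and $\cV_\infty$ be its fibers at the tangential base points given by the parameters $w$ and $1/w$.

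Let $E^\circ$ be the Tate curve with its origin removed, over the algebraic closure of $\bQ((q))$. We realize this closure by Puiseux series, so that $\Gal(\Qbar/\bQ)$ acts on it through the coefficients.

\begin{proposition}[Local systems on the Tate curve]\label{prop:tate}
The group $\pi_1(E^\circ)$ can be identified with the profinite completion $\widehat F_2$ so that the following hold.
\begin{enumerate}
\item The outer action of $\Gal(\Qbar/\bQ)$ normalizes the closure of the image of $\Gamma$ in $\Out(\widehat F_2)$. It acts on the conjugacy class of the commutator of the two generators through the cyclotomic character.
\item There is a $\Gal(\Qbar/\bQ)$-equivariant equivalence between local systems on $E^\circ$ and pairs $(\cV,\kappa)$. Here $\cV$ is a local system on $U_{\Qbar}$, and $\kappa\colon\cV_0\to\cV_\infty$ is an isomorphism carrying the local monodromy at $0$ to the inverse of the local monodromy at $\infty$.
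\item The local system with monodromy $(A,B)$ corresponds to the local system $\cV$ with local monodromies $A$, $BA^{-1}B^{-1}$, $[A,B]^{-1}$ at $0$, $\infty$, $1$, together with $\kappa=B$.
\end{enumerate}
\end{proposition}

\begin{proof}[Source]
The Tate curve splits the map from the fundamental group of the moduli stack of elliptic curves over $\bQ$ onto $\Gal(\Qbar/\bQ)$. The kernel of this map is the profinite completion of $\SL_2(\bZ)$, and the commutator generates inertia at the origin. This gives (a); see \cite[\S2]{Ch24}. Parts (b) and (c) are the Galois-equivariant van Kampen theorem for the degeneration with local equation $w\cdot(q/w)=q$ at the node. It is due to Ihara and Nakamura \cite{IN}, and is worked out for the Tate curve in \cite{Na}. See also \cite[\S4]{Ch24}.
\end{proof}

By (a), an element of $G_K$ preserves the image of a representation up to conjugation. It replaces $[A,B]$ by a conjugate of $[A,B]^c$, where $c\equiv1\pmod N$ and $c$ is prime to the order of $[A,B]$. Since $t^c=t$, the condition $\rk([A,B]-t)=1$ is preserved. So $G_K$ acts on $Y$ and permutes the $\Gamma$-orbits.

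For a unit $f$ on $U_K$, let $\cL_x(f)$ be the rank one Kummer sheaf attached to $f^{1/N}$ whose monodromy around a simple zero of $f$ is $[x]$. Let $(A,B)\in\cX_t(G)$ correspond to $(\cV,\kappa)$, and put
\[
 \cH=\cV\otimes\cL_\theta(1-w).
\]
The local monodromies of $\cH$ at $0$ and $\infty$ are $A$ and $(tBAB^{-1})^{-1}$. At $1$ the local monodromy is the pseudo-reflection $t[A,B]^{-1}$. By Lemma~\ref{lem:cauchy}(c), $\cH$ is irreducible and its isomorphism class is fixed by $G_K$.

For $\sigma\in G_K$, an isomorphism $\sigma^*\cH\cong\cH$ is unique up to a scalar. Normalize it so that it fixes a chosen $a_1$-eigenvector in $\cH_0$. The normalized isomorphisms form a descent datum. This gives a model of $\cH$ over $K$, and hence a model of $\cV$.

The group $G_K$ now acts on the tangential fibers. It commutes with the local monodromies at $0$ and $\infty$, since their orders divide $N$. Let $\psi_i$ be its character on the $a_i$-eigenline of $\cH_0$, and let $\psi_i'$ be its character on the $(ta_i)^{-1}$-eigenline of $\cH_\infty$.

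\begin{lemma}\label{lem:translation}
The group $G_K$ preserves $Y_A$ and acts on it through the homomorphism
\[
 J_A=(\psi_1'/\psi_1,\dots,\psi_n'/\psi_n)\colon G_K\longrightarrow T_A^\Phi.
\]
\end{lemma}

\begin{proof}
The leading coefficients of $1-w$ at the two tangential base points are $1$ and $-1$. Both are $(N/2)$th powers in $K$, so $G_K$ acts trivially on the two fibers of $\cL_\theta(1-w)$. Hence $\psi_i$ and $\psi'_i$ are also the characters on the $a_i$-eigenline of $\cV_0$ and on its image under $\kappa$.

By Lemma~\ref{lem:torsor}, every element of $Y_A$ is represented by the same $\cV$ with some gluing $\kappa$. Indeed, $(A,zB)$ is conjugate to $(A,Bz)$ for $z\in T_A$. An element $\sigma\in G_K$ carries $(\cV,\kappa)$ to $(\cV,\sigma\kappa\sigma^{-1})$, and $\sigma\kappa\sigma^{-1}=\kappa\circ J_A(\sigma)$. The result lies in $Y_A$, so $J_A(\sigma)\in T_A^\Phi$.
\end{proof}

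\subsection{Frobenius elements and Jacobi sums}\label{sec:frobenius}

Let $\fl\nmid Np$ be a prime of $K$, with residue field $\bF_\fl$ and geometric Frobenius $\Frob_\fl$. On $\bG_m$ over $\bF_\fl$, the trace function of $\cL_x(w)$ is the reduction of a character $\chi_x\colon\bF_\fl^\times\to\mu_N$. This character is the $N$th power residue symbol raised to the power $\pm Nx$. The sign depends only on conventions, and not on $x$ or $\fl$. For $x\in\frac2N\bZ/\bZ$ we have $\chi_x(-1)=1$.

Choose a nontrivial additive character $\eta$ of $\bF_\fl$, and put
\[
 g(x)=-\sum_{w\in\bF_\fl^\times}\chi_x(w)\eta(w),\qquad
 \fj_\fl(x)=\frac{g(x)\,g(-x-\theta)}{g(-\theta)} .
\]
For $x\ne0,-\theta$, the number $\fj_\fl(x)\in K$ is a Jacobi sum, and it is a unit at $\fp$. Nonresonance allows us to take $x=x_i-x_j$ for $i\ne j$.

\begin{lemma}\label{lem:frobenius}
For all but finitely many $\fl$,
\[
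 J_A(\Frob_\fl)_i\equiv\prod_{j\ne i}\frac{\fj_\fl(x_i-x_j)}{\fj_\fl(x_j-x_i)}\pmod\fp .
\]
\end{lemma}

\begin{proof}
The character $\psi_i$ gives the Galois action on the inertia invariants of $\cH\otimes\cL_{-x_i}(w)$ at $0$. Likewise $\psi_i'$ gives the action on the inertia invariants of $\cH\otimes\cL_{-x_i-\theta}(w)$ at $\infty$. For all but finitely many $\fl$, the sheaf $\cH$ specializes to a tame local system on $U_{\bF_\fl}$ with the same geometric monodromy, and these invariants commute with specialization \cite[Expos\'e~XIII]{SGA1}. So we may compute over $\bF_\fl$.

Let $\cK$ be Katz's hypergeometric $\Qbar_p$-sheaf on $\bG_m$ over $\bF_\fl$, with upper characters $\chi_{x_j}$ and lower characters $\chi_{x_j+\theta}$. The two sets of characters are disjoint. By \cite[\S8.2 and Theorem~8.4.2]{Ka}, the sheaf $\cK$ has the following properties.
\begin{itemize}
\item It is the middle extension to $\bG_m$ of a tame, geometrically irreducible lisse sheaf of rank $n$ on $U$.
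\item Its local monodromy is that of the sum of the Kummer sheaves of the $\chi_{x_j}$ at $0$, that of the sum of the Kummer sheaves of the $\chi_{x_j+\theta}$ at $\infty$, and a pseudo-reflection at $1$.
\item Let $\cK_x$ be its twist by the Kummer sheaf of $\chi_x$, for $x\in\frac2N\bZ/\bZ$. Then $H^1_c(\bG_{m,\overline\bF_\fl},\cK_x)$ has dimension one, and Frobenius acts on it by
\begin{equation}\label{eq:mellin}
 \prod_{j=1}^n g(x+x_j)\,g(-x-x_j-\theta).
\end{equation}
\end{itemize}
The last property is the K\"unneth formula for the multiplicative convolution that defines $\cK$.

Compare the extension of $\cK_x$ by zero to $\bP^1$ with its direct image. The latter has no global sections, so the inertia invariants at $0$ and $\infty$ inject into $H^1_c$. Therefore \eqref{eq:mellin} is the Frobenius eigenvalue on the invariant line at $0$ when $x=-x_i$. It is the eigenvalue on the invariant line at $\infty$ when $x=-x_i-\theta$. The second value divided by the first is
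\[
 \prod_{j=1}^n\frac{g(x_j-x_i-\theta)\,g(x_i-x_j)}{g(x_j-x_i)\,g(x_i-x_j-\theta)}
 =\prod_{j\ne i}\frac{\fj_\fl(x_i-x_j)}{\fj_\fl(x_j-x_i)} .
\]

Finally, choose a lattice in $\cK|_U$ and reduce it modulo $\fp$. The $a_j$ are distinct, so the eigenlines at $0$ and $\infty$ reduce to eigenlines. By Lemma~\ref{lem:cauchy}(c), the reduction is geometrically irreducible and geometrically isomorphic to the specialization of $\cH$. The two therefore differ by a character of $\Gal(\overline\bF_\fl/\bF_\fl)$, and this character cancels in $\psi'_i/\psi_i$.
\end{proof}

Extend $\fl\mapsto\fj_\fl(x)$ multiplicatively to ideals. Write $\langle x\rangle\in[0,1)$ for the fractional part. For $\nu\in(\bZ/N)^\times$, let $\sigma_\nu\in\Gal(K/\bQ)$ be the element that raises roots of unity to the power $\nu$.

\begin{theorem}[Stickelberger, Weil \cite{We}]\label{thm:weil}
Let $x\in\frac2N\bZ/\bZ$ with $x\ne0,-\theta$. For every integer $\alpha$ of $K$ with $\alpha\equiv1\pmod{N^2}$,
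\[
 \fj_{(\alpha)}(x)=\prod_{\nu\in(\bZ/N)^\times}
 \sigma_\nu^{-1}(\alpha^*)^{\langle\nu x\rangle+\langle-\nu x-\nu\theta\rangle-\langle-\nu\theta\rangle}.
\]
Here $\alpha^*$ is $\alpha$ or its complex conjugate, according to the sign in the description of $\chi_x$.
\end{theorem}

The exponents that result for $J_A$ are the integers
\begin{equation}\label{eq:m}
 m_i(\nu)=\sum_{j\ne i}s\bigl(\nu\theta,\nu(x_i-x_j)\bigr),\qquad
 s(\theta,x)=\langle x\rangle+\langle-x-\theta\rangle-\langle-x\rangle-\langle x-\theta\rangle .
\end{equation}
Let $\|\theta\|$ be the distance from $\theta$ to $\bZ$. For $x\ne0,\pm\theta$, direct substitution gives
\begin{equation}\label{eq:s}
 s(\theta,-x)=s(-\theta,-x)=-s(\theta,x),\qquad
 s(\theta,x)=-1\quad\text{if }0<x<\|\theta\|.
\end{equation}
In particular $\sum_im_i(\nu)=0$, so $m(\nu)=(m_1(\nu),\dots,m_n(\nu))$ is a cocharacter of $T_A$.

\subsection{Places with clustered exponents}\label{sec:places}

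\begin{lemma}\label{lem:places}
There is $M$, depending only on $n$, such that for $M$-generic $A$ the cocharacters $m(\nu)$ generate a group containing twice the cocharacter lattice of $T_A$.
\end{lemma}

\begin{proof}
Fix an ordering of $\{1,\dots,n\}$. We first find $\nu$ such that $\|\nu\theta\|>1/10$ and the points $\nu x_1,\dots,\nu x_n$ lie in this order on an arc of $\bR/\bZ$ of length less than $1/10$.

Choose a smooth function $f\ge0$ on $(\bR/\bZ)^r$ with integral one, supported on the open set where $u_1,\dots,u_r,0$ lie in the given order on such an arc. Put
\[
 F(u_0,u)=\bigl(\tfrac34-\cos2\pi u_0\bigr)f(u).
\]
Since $\cos(\pi/5)>3/4$, it suffices to show that
\[
 F\bigl(\nu\theta,\nu(x_1-x_n),\dots,\nu(x_r-x_n)\bigr)
\]
has positive average over $\nu\in(\bZ/N)^\times$.

Expand $F$ in its Fourier series. By the formula for Ramanujan sums, the frequency $(c_0,c)$ contributes $\widehat F(c_0,c)\mu(o)/\varphi(o)$ to the average. Here $o$ is the order of $c_0\theta+\sum_ic_i(x_i-x_n)$, and $\mu$ and $\varphi$ are the functions of M\"obius and Euler. The frequencies with $c=0$ contribute $3/4-\mu(o)/\varphi(o)$ in total, where $o>1$ is the order of $\theta$. This is at least $1/4$.

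Choose a finite set of frequencies outside which $\sum|\widehat F|<1/8$. For a frequency in this set with $c\ne0$, the vector $o\cdot(c_0,c)$ gives a multiplicative relation of the kind in Definition~\ref{def:generic}. So $M$-genericity forces $o\gg M$. For large $M$, these frequencies contribute less than $1/8$ in absolute value. The average is then positive, and $M$ depends only on the $n!$ chosen functions $f$.

For the $\nu$ just found, \eqref{eq:s} shows that the entries of $m(\nu)$, read in the given order, are $n-1,n-3,\dots,1-n$. Take two orderings that differ by exchanging adjacent indices $i$ and $j$. The corresponding cocharacters differ by $\pm2(e_i-e_j)$, where $e_1,\dots,e_n$ is the standard basis. The vectors $e_i-e_j$ generate the cocharacter lattice.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:galois}}\label{sec:image}

Only the statement about the image remains. By \eqref{eq:phi}, the group $T'$ of points of $T_A$ fixed by $\Phi^d$ consists of the points with coordinates in $\bF_{p^d}$. Consider the homomorphism
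\[
 \operatorname{Nm}(z)=z\,\Phi(z)\cdots\Phi^{d-1}(z).
\]
It maps $T'$ onto $T_A^\Phi$. Indeed, $\operatorname{Nm}$ is an isogeny of $T_A$, because $(\Phi-1)\operatorname{Nm}=\Phi^d-1$. The same identity shows that every preimage of a $\Phi$-fixed point lies in $T'$.

Fix $\nu\in(\bZ/N)^\times$ and $\xi\in\bF_{p^d}^\times$. We claim that $\operatorname{Nm}(\xi^{m(\nu)})$ lies in the image of $J_A$.

The order of $p$ modulo $N$ is $d$, so the primes of $K$ above $p$ have residue field $\bF_{p^d}$. Let $N'$ be a multiple of $N^2$ that is prime to $p$ and divisible by all primes not above $p$ that were excluded in Lemma~\ref{lem:frobenius}. By the Chinese remainder theorem there is $\alpha\equiv1\pmod{N'}$ such that $\sigma_\nu^{-1}(\alpha^*)\equiv\xi\pmod\fp$, and such that $\alpha^*\equiv1$ at the other primes above $p$. Modulo $\fp$, the element $\sigma_{\nu'}^{-1}(\alpha^*)$ then equals $\xi^{p^h}$ if $\nu'=\nu p^{-h}$, and it equals $1$ for all other $\nu'$.

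The image of $J_A$ is a group. Apply Lemma~\ref{lem:frobenius} to the prime factors of $(\alpha)$, and then apply Theorem~\ref{thm:weil}. We find that the image contains
\begin{equation}\label{eq:element}
 \prod_{h=0}^{d-1}\xi^{\,p^h\,m(\nu p^{-h})}.
\end{equation}
We have $x_{\pi(i)}=\epsilon px_i$ and $\theta=\epsilon p\theta$. So \eqref{eq:m} and \eqref{eq:s} give $m_{\pi(i)}(\nu' p^{-1})=\epsilon\,m_i(\nu')$ for every $\nu'$. By \eqref{eq:phi}, the map $\Phi$ therefore carries each factor of \eqref{eq:element} to the next. Thus \eqref{eq:element} equals $\operatorname{Nm}(\xi^{m(\nu)})$, which proves the claim.

If $A$ is $M$-generic, Lemma~\ref{lem:places} shows that the elements $\xi^{m(\nu)}$ generate a group containing the squares of $T'$. Taking norms, we find that the image of $J_A$ contains the squares of $T_A^\Phi$. \qed

\section{Joining two fibers}\label{sec:fibers}

In this section $k$ is algebraically closed and $t\in k\setminus\{0,1\}$. Let $\cp\colon\SL_n\to\bA^r$ send a matrix to the coefficients of its characteristic polynomial. Let $\Delta\subset\bA^r$ be the discriminant hypersurface, which is irreducible. For a nonresonant $y=(A,B)\in\cX_t$, consider
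\[
 h_y\colon T_A\longrightarrow\bA^r,\qquad z\longmapsto\cp(zB).
\]
By Lemma~\ref{lem:cauchy}(b), up to isomorphism over $\bA^r$ this map depends only on $t$ and the eigenvalues of $A$. We write $B_I$ for the principal minor of a matrix $B$ on the index set $I$.

\subsection{The branch divisor}

The first lemma is Friedland's solution of the multiplicative inverse eigenvalue problem \cite{Fr}, stated for families.

\begin{lemma}\label{lem:finite}
Let $B$ be an $n\times n$ matrix over a noetherian ring $\Lambda$ whose principal minors are units. Then $z\mapsto\cp(zB)$ is a finite morphism from the scheme of diagonal $z$ with $\det(zB)=1$ to $\bA^r_\Lambda$. In particular, $h_y$ is finite and flat.
\end{lemma}

\begin{proof}
Up to sign, the coefficients of the characteristic polynomial of $zB$ are the forms
\[
 E_j(z)=\sum_{|I|=j}B_I\prod_{i\in I}z_i\qquad(1\le j\le n).
\]
Over a field, if exactly $j\ge1$ coordinates of $z$ are nonzero, then $E_j(z)\ne0$. So the $E_j$ have no common zero in $\bP^{n-1}_\Lambda$. By the graded Nakayama lemma, $\Lambda[z]$ is finite over $\Lambda[E_1,\dots,E_n]$. Now set $E_n=1$.

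This applies to $h_y$ by Lemma~\ref{lem:cauchy}(a). A finite map between smooth varieties of the same dimension is flat.
\end{proof}

In the rest of this subsection $k$ has characteristic zero. Let $\Br(y)$ be the finite set of irreducible hypersurfaces in $\bA^r$ over whose generic point $h_y$ is not \'etale.

\begin{lemma}\label{lem:discriminant}
The hypersurface $\Delta$ does not belong to $\Br(y)$.
\end{lemma}

\begin{proof}
Take $A$ diagonal. Let $\delta(z_1,\dots,z_n)$ be the discriminant of the characteristic polynomial of $zB$. It is homogeneous, and the multiplication map $\bG_m\times D\to\bG_m^n$ is \'etale. So it suffices to show that $\delta$ is not divisible by the square of any polynomial $f$ other than a monomial. Then $h_y^*\Delta$ is reduced, as required.

For $\omega\in\bZ^n$, let $\init_\omega$ denote the sum of the terms of largest $\omega$-weight. This operation is multiplicative. If $f$ is not a monomial, its Newton polytope has an edge, whose normal cone has dimension $n-1$. In this cone we can choose $\omega$ for which at most one equality $\omega_i=\omega_j$ with $i<j$ holds. For this $\omega$, the polynomial $\init_\omega f$ is not a monomial. So it is enough to show, for all such $\omega$, that $\init_\omega\delta$ is a monomial times a squarefree polynomial.

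Renumber so that $\omega_1\ge\dots\ge\omega_n$. Replace $z_i$ by $s^{\omega_i}z_i$, and let $s\to\infty$. The principal minors of $B$ are nonzero, so the Newton polygon of the characteristic polynomial shows that the eigenvalues have leading terms $\ell_is^{\omega_i}$. If $\omega_i$ is not repeated, then $\ell_i$ is a nonzero constant times $z_i$. If no weight is repeated, $\init_\omega\delta$ is therefore a monomial.

Suppose that $\omega_j=\omega_{j+1}$. Put $I=\{1,\dots,j-1\}$, $b=B_{I\cup\{j\}}$ and $b'=B_{I\cup\{j+1\}}$. Then $\ell_j$ and $\ell_{j+1}$ are the roots of
\[
 B_IX^2-(bz_j+b'z_{j+1})X+B_{I\cup\{j,j+1\}}z_jz_{j+1}.
\]
Their product is a monomial. Hence $\init_\omega\delta$ is a monomial times
\[
 (bz_j+b'z_{j+1})^2-4cz_jz_{j+1},\qquad c=B_IB_{I\cup\{j,j+1\}} .
\]
This binary form has discriminant $16c(c-bb')$. By Sylvester's determinant identity, $bb'-c$ is a product of two minors of $B$. All minors of $B$ are nonzero by Lemma~\ref{lem:cauchy}(a), so the form is squarefree.
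\end{proof}

\begin{lemma}\label{lem:moving}
Let $P$ be a point of $\bA^r\setminus\Delta$. The nonresonant $A\in D$ for which $h_{(A,B)}$ is \'etale over $P$ form a nonempty open subset of $D$.
\end{lemma}

\begin{proof}
We may compute $h_{(A,B)}$ with the matrix that has entries $(1-t)a_i/(a_i-ta_j)$, using the source described in Lemma~\ref{lem:finite}. The resulting family of maps is finite, so being \'etale over $P$ is an open condition on $A$.

Put $a_i=s^{2i-n-1}$. The entries become $(1-t)/(1-ts^{2(j-i)})$. They are regular at $s=0$, where they form a unipotent upper triangular matrix. By Lemma~\ref{lem:finite}, the family is finite over a neighborhood of $s=0$. Its member at $s=0$ is $\cp|_D$, which is \'etale outside $\Delta$. So the members for all but finitely many $s$ are \'etale over $P$.
\end{proof}

\subsection{An irreducible fiber product}

For nonresonant $y=(A,B)$ and $y'=(A',B')$ in $\cX_t$, put
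\[
 W(y,y')=\{(z,z',b)\in T_A\times T_{A'}\times D:\ \cp(z^2B)=\cp(z'^2B')=\cp(b^2)\}.
\]
By Lemma~\ref{lem:finite} it is finite and flat over $\bA^r$, so every irreducible component dominates $\bA^r$. Up to isomorphism it depends only on $t$ and on the eigenvalues of $A$ and $A'$.

\begin{proposition}\label{prop:joining}
There is $C_0$, depending only on $n$, with the following property. Suppose that the characteristic of $k$ is zero or greater than $C_0$, and let $y\in\cX_t$ be nonresonant. Then there is a hypersurface $H_y\subset D$, of degree at most $C_0$, such that $W(y,y')$ is irreducible whenever $A'$ is nonresonant and conjugate to a point of $D\setminus H_y$.
\end{proposition}

\begin{proof}
Suppose first that $k$ has characteristic zero. By Lemma~\ref{lem:discriminant}, each member of $\Br(y)$ contains a point outside $\Delta$. Apply Lemma~\ref{lem:moving} to these points. For $A'$ in a dense open subset of $D$, the sets $\Br(y)$, $\Br(y')$ and $\{\Delta\}$ are then pairwise disjoint.

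Squaring is \'etale on a torus. So these three sets are the sets of branch divisors of the three covers of $\bA^r$ whose fiber product is $W(y,y')$. Let $L_1,L_2,L_3$ be the Galois closures of their function fields over $k(\bA^r)$. The intersection of one $L_i$ with the compositum of the other two is unramified over every divisor of $\bA^r$. By purity of the branch locus and the simple connectedness of $\bA^r$, this intersection is $k(\bA^r)$. Thus the $L_i$ are linearly disjoint, the generic fiber of $W(y,y')$ is the spectrum of a field, and $W(y,y')$ is irreducible.

We now spread out. The triples $(t,A,A')$, with $A,A'\in D$ nonresonant, are the points of a scheme of finite type over $\bZ$. Those for which $W$ is geometrically irreducible form a constructible subset $\Sigma$ \cite[Th\'eor\`eme~9.7.7]{EGA}. The set of $(t,A)$ over which the fiber of $\Sigma$ is not dense in $D$ is again constructible. It has no point of characteristic zero, so it lies over finitely many primes. Away from these primes, the complements of the fibers of $\Sigma$ form a constructible family of non-dense subsets of $D$. By noetherian induction on the base, they lie in hypersurfaces of bounded degree.
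\end{proof}

\section{Collation}\label{sec:collation}

Fix $M$ as in Theorem~\ref{thm:galois}. From now on, \emph{generic} means $M$-generic. In a maximal torus, the non-generic elements lie on boundedly many hypersurfaces of bounded degree, because the characters in Definition~\ref{def:generic} are nontrivial on the torus.

\subsection{Proof of Theorem~\ref{thm:generic}}\label{sec:proof}

Let $p$ be large in terms of $n$, and let $\cG$ be the group of permutations of $Y$ generated by $\Gamma$ and $G_K$. Let $S$ be the torus of \S\ref{sec:rational}, and let $b_0$ be a generator of $S^\Phi$.

\emph{Step 1: joining two generic pairs under $\cG$.} Let $y=(A,B)$ and $y'=(A',B')$ be generic pairs in $\cX_t(G)$ such that $W(y,y')$ is irreducible. Consider the $\Phi$-stable variety
\[
 W'=\{(z,z',b)\in T_A\times T_{A'}\times S:\ \cp(z^2B)=\cp(z'^2B')=\cp(b_0b^2)\}.
\]
Over $\Omega$ it is isomorphic to $W(y,y')$, since $b_0$ has a square root in $S$. It has bounded complexity, so it has $p^r+O(p^{r-1/2})$ points fixed by $\Phi$. The projection $W'\to S$ is finite, so $b_0b^2$ fails to be generic at only $O(p^{r-1})$ of these points. Choose a fixed point $(z,z',b)$ for which $b_1=b_0b^2$ is generic.

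By Theorem~\ref{thm:galois}, the group $G_K$ moves $y$ to $(A,z^2B)$ and $y'$ to $(A',z'^2B')$. The move $\rho$ carries both of these pairs into $Y_{b_1}$, which is a torsor under $S^\Phi$. On this torsor, $G_K$ supplies the translations by all squares, and $\tau$ supplies the translation by $b_1$. Together these generate $S^\Phi=\langle b_0\rangle$. So $y$ and $y'$ lie in the same $\cG$-orbit.

\emph{Step 2: a Galois-stable $\Gamma$-orbit.} Let $y_1$ and $y_2$ be generic pairs in $\cX_t(G)$. Identify $S$ with $D$ by a conjugation over $\Omega$. Only $O(p^{r-1})$ elements of $S^\Phi$ are non-generic or lie on the hypersurfaces $H_{y_1}$ and $H_{y_2}$ of Proposition~\ref{prop:joining}. The group $S^\Phi$ has $\gg p^r/\log\log p$ generators, so some generator $A'$ is generic and avoids both hypersurfaces.

By Lemma~\ref{lem:torsor}, the fiber $Y_{A'}$ is nonempty and is a single orbit of $\tau$. Let $O\subset Y$ be the $\Gamma$-orbit containing it. Each $\sigma\in G_K$ permutes the $\Gamma$-orbits and preserves $Y_{A'}$, so $\sigma O=O$. Hence $O$ is an orbit of $\cG$. Step 1, applied to $y_i$ and a pair $(A',B')\in\cX_t(G)$, shows that $O$ contains both $y_1$ and $y_2$. \qed

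\subsection{Proof of Theorem~\ref{thm:main}}

The product of the expressions $t^{c_0}a_1^{c_1}\cdots a_n^{c_n}-1$ of Definition~\ref{def:generic} is symmetric in the $a_i$. It is therefore a regular function on $\cX$, and the generic pairs form the open subscheme $\cX^{\rm gen}$ on which it is invertible. Put
\[
 \cZ=\cX\setminus\bigcup_{\gamma\in\Gamma}\gamma\,\cX^{\rm gen},
\]
with its reduced structure. For large $p$, generic pairs exist in $\cX_t(G)$ by Lemma~\ref{lem:torsor}. So part (b) follows from Theorem~\ref{thm:generic}.

By Proposition~\ref{prop:irreducible} and Lemma~\ref{lem:cauchy}, the variety $\cX_t$ is irreducible and $\cX_t^{\rm gen}$ is nonempty. So $\cZ_t$ is a proper closed invariant subset, and its points do not have dense orbits.

It remains to show that the orbit of a point $y\in\cX_t^{\rm gen}(\bC)$ is dense. Suppose that a polynomial $f$ vanishes on this orbit but not at some $y'\in\cX_t^{\rm gen}(\bC)$. Choose a finitely generated subring $\Lambda\subset\bC$ such that $y,y'\in\cX^{\rm gen}(\Lambda)$, the coefficients of $f$ lie in $\Lambda$, and $f(y')$ is a unit. This ring maps to a number field, and hence onto $\bF_p$ for infinitely many $p$.

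Take such a prime $p>p_0$. By Theorem~\ref{thm:generic}, the reduction of $y'$ is conjugate to the reduction of $\gamma y$ for some $\gamma\in\Gamma$. The identity $f(g\cdot\gamma y\cdot g^{-1})=0$ holds in the coordinate ring of $\GL_n$ over $\Lambda$, so it persists modulo $p$. Hence $f(y')$ reduces to zero, a contradiction. \qed

\subsection{Proof of Corollaries~\ref{cor:nielsen} and~\ref{cor:lifting}}\label{sec:corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:nielsen}]
The complement of the orbit lies in $\cX_t\setminus\cX_t^{\rm gen}$. This is a proper closed subset of the irreducible variety $\cX_t$, of bounded complexity. The bound $O(1/p)$ follows from the Lang--Weil estimates.

Let $H\subset G$ be generated by a pair in the orbit. By Lemma~\ref{lem:torsor} and Theorem~\ref{thm:generic}, the group $H$ contains a $\GL_n(\Omega)$-conjugate of every generic $A\in G$. Since $T_A$ is connected, Lang's theorem shows that this element is conjugate to $A$ in $G$. So the conjugates of $H$ cover all but a proportion $O(1/p)$ of $G$.

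By Fulman and Guralnick \cite{FG}, the conjugates of a proper subgroup of a finite simple group of Lie type of bounded rank miss a proportion of the group that is bounded away from zero. For large $p$, the group $H$ therefore maps onto $G$ modulo its center. Since $G$ is perfect, $H=G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lifting}]
It suffices to find one pair in $\SL_n(\bZ)$ that lies in $\cX_{-1}^{\rm gen}(\bC)$. Its reduction is generic for large $p$, and $\Gamma$ commutes with reduction, so Theorem~\ref{thm:main}(b) then applies. Pairs over $\bF_p$ that are conjugate over $\Omega$ are conjugate over $\bF_p$.

Let $\gamma_1,\dots,\gamma_n$ be the roots of $X^n-X-1$. Its Galois group is the full symmetric group \cite{Os}. Consider the vectors $c\in\bZ^n$ of sum zero for which $\prod_i\gamma_i^{c_i}$ is a root of unity. They span a subrepresentation of the standard representation, which is irreducible. If one of them were nonzero, all the $\gamma_i$ would have the same absolute value, necessarily one. But one root is real and greater than one. So there is no such nonzero vector.

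Put $\beta=\gamma_1^2$. By the above, its conjugates $\gamma_i^2$ are distinct. Let $A$ be multiplication by $\beta$ on $\bZ[\beta]$, in the basis $1,\beta,\dots,\beta^{n-1}$. Then $A\in\SL_n(\bZ)$, and $A$ is generic for $t=-1$.

Let $B_0=\diag(1,-1,1,\dots)$. The matrix $AB_0+B_0A$ kills the first $n-1$ basis vectors, so it has rank one by Lemma~\ref{lem:cauchy}(a). The ring $\bZ[\beta]$ contains a unit of norm $-1$: take $-1$ if $n$ is odd, and $\gamma_1=\beta^{n/2}-1$ if $n$ is even. Let $u$ be multiplication by a unit of norm $\det B_0$, and put $B=uB_0$. Then $B\in\SL_n(\bZ)$, and $AB+BA=u(AB_0+B_0A)$ has rank one.
\end{proof}

\end{document}
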